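# Brunn–Minkowski inequalities for fractional Cheeger constants and principal frequencies

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Brunn–Minkowski inequality for the fractional Cheeger constant of arbitrary bounded open sets. We show that every convex body has exactly one fractional Cheeger set, that this set is convex, and we characterize the bodies that are their own Cheeger sets. For the first Dirichlet eigenvalue of the fractional Laplacian we prove the Brunn–Minkowski inequality for centrally symmetric convex bodies, with its equality cases and its logarithmic strengthening, although the ground state need not be log-concave. We also prove the inequality for the fractional torsional rigidity and a range of Poincaré–Sobolev constants, on arbitrary bounded open sets.

## 1. Introduction

Throughout, $n\ge2$, $0<s<1$ and $0<\alpha<2$. The fractional perimeter and the Gagliardo energy are
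$$P_s(E)=\int_E\int_{E^c}\frac{dy\,dx}{|x-y|^{n+s}},\qquad \mathcal E(u)=\frac12\iint\frac{(u(x)-u(y))^2}{|x-y|^{n+\alpha}}\,dx\,dy .$$
For a nonempty bounded open set $\Omega\subset\mathbb R^n$ and $1\le q\le2$, put
$$h_s(\Omega)=\inf_{E\Subset\Omega,\ |E|>0}\frac{P_s(E)}{|E|},\qquad \lambda_q(\Omega)=\inf_{0\ne u\in C_c^\infty(\Omega)}\frac{\mathcal E(u)}{\|u\|_q^2}.$$
Here $h_s$ is the fractional Cheeger constant of Brasco, Lindgren and Parini [BLP]. Up to normalization, $\lambda_2$ is the first Dirichlet eigenvalue of $(-\Delta)^{\alpha/2}$, and $1/\lambda_1$ is the fractional torsional rigidity.

For a convex body $K$ these quantities refer to its interior. By dilation and mollification, the infima may then be taken over all $E\subset K$ and all $u\in L^2$ vanishing outside $K$. A set $E\subset K$ attaining $h_s(K)$ is a *Cheeger set*.

### Previous results

In the local theory, the Brunn–Minkowski inequality is due to Brascamp and Lieb [BL] for the eigenvalue, to Borell [Bo2] for torsion, and to Colesanti [Co] for $1<q<2$. For the Cheeger constant it follows from [CCS] by letting $p\to1$. Convexity and uniqueness of the Cheeger set of a convex body, and the curvature criterion for a body to be its own Cheeger set, are theorems of Alter, Caselles and Chambolle [ACC] and of Alter and Caselles [AC]. Liu, Lu and Sun [LLS2] recently proved logarithmic inequalities for the local eigenvalue and torsion.

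In the nonlocal theory the following is known.

- Liu, Lu and Sun [LLS1] proved the Brunn–Minkowski inequality for $P_s$ on convex bodies. Riesz energies are treated there and in [LWZ].
- For Riesz capacity it holds when $\alpha\le1$, by Novaga–Ruffini [NR] and Clark–Laugesen [CL].
- Liu, Shi and Zhang [LSZ] proved that the torsion function of a convex domain is $1/\alpha$-concave, settling a conjecture of Kulczycki [Ku]. They also treat linear Poisson problems.
- De Nitti, Fernández-Real, Grube and Prasad [DFGP] showed that the fractional ground state of a thin ellipsoid is *not* log-concave. So the pointwise inequality behind the classical eigenvalue theorem is false, even for symmetric bodies.

To my knowledge, no Brunn–Minkowski inequality was known for $h_s$ or for any $\lambda_q$, and convexity and uniqueness of fractional Cheeger sets in general convex bodies were open.

### New results

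The fractional mean curvature of $E$ at $x$ is
$$H_E(x)=\lim_{\varepsilon\to0}\int\frac{\mathbf 1_{E^c}(y)-\mathbf 1_E(y)}{(\varepsilon^2+|x-y|^2)^{(n+s)/2}}\,dy .$$
It exists in $(0,\infty]$ at every boundary point of a convex body.

**Theorem A (the fractional Cheeger problem).**

1. For all nonempty bounded open sets $\Omega_0,\Omega_1\subset\mathbb R^n$,
$$h_s(\Omega_0+\Omega_1)^{-1/s}\ge h_s(\Omega_0)^{-1/s}+h_s(\Omega_1)^{-1/s}.$$
2. Up to null sets, every convex body $K$ has exactly one Cheeger set $C_K$, and it is convex. More generally, for $|C_K|\le V\le|K|$, the minimizer of $P_s$ among subsets of $K$ of volume $V$ is unique and convex.
3. $C_K=K$ if and only if $H_K\le P_s(K)/|K|$ everywhere on $\partial K$.

For origin-symmetric convex bodies with support functions $h_K,h_L$, write
$$K^{1-t}L^t=\{x:\ x\cdot\xi\le h_K(\xi)^{1-t}h_L(\xi)^t\ \text{ for all }\xi\}.$$

**Theorem B (the first eigenvalue).** Let $K,L$ be convex bodies.

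1. Suppose that the isometries of $K+L$ have exactly one common fixed point, as happens when $K$ and $L$ are centrally symmetric. Then
$$\lambda_2(K+L)^{-1/\alpha}\ge\lambda_2(K)^{-1/\alpha}+\lambda_2(L)^{-1/\alpha}.$$
2. If $K,L$ are origin-symmetric and $0<t<1$, then
$$\lambda_2(K^{1-t}L^t)\le\lambda_2(K)^{1-t}\lambda_2(L)^t .$$
For such bodies, equality holds in part 1 if and only if they are dilates.

**Theorem C (torsion and Poincaré–Sobolev constants).** Let $1\le q\le\frac{2+\alpha}{1+\alpha}$ and $\kappa=\alpha+n(2-q)/q$. For all nonempty bounded open sets,
$$\lambda_q(\Omega_0+\Omega_1)^{-1/\kappa}\ge\lambda_q(\Omega_0)^{-1/\kappa}+\lambda_q(\Omega_1)^{-1/\kappa}.$$
For convex sets, equality holds if and only if they are homothetic. On a convex set, the positive extremal $u$ of $\lambda_q$ has $u^{(2-q)/\alpha}$ concave.

For $q=1$ the last sentence is due to [LSZ]. For $q>1$ it is a fractional version of Kennington's theorem [Ke] on the Lane–Emden equation.

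I do not know whether the symmetry assumption in Theorem B(1) can be removed, and I do not determine the equality cases in Theorem A(1). The remaining exponents for chord integrals [LLS1] and for capacity [CL] are not addressed.

The main idea for Theorem A(1) is to add a dimension. The global condition $h_s(\Omega)<a$ is detected by a compact subset of $\Omega\times\mathbb R$ satisfying a *pointwise* curvature bound, and such bounds survive Minkowski addition. For Theorem B we work in path space and interpolate the scales of the jumps geometrically.

## 2. Tools

Fix $0<t<1$. Let $M_p(a,b)=((1-t)a^p+tb^p)^{1/p}$, with the usual limits at $p=0$ and $p=-\infty$, and with $M_p(a,b)=0$ if $ab=0$.

**Borell–Brascamp–Lieb inequality (BBL)** [Bo1, BL]. Let $p\ge-1/d$, and let $f_0,f_1,f\ge0$ be integrable on $\mathbb R^d$ with $f((1-t)x+ty)\ge M_p(f_0(x),f_1(y))$ for all $x,y$. Then
$$\int f\ge M_{p/(1+dp)}\Big(\int f_0,\int f_1\Big).$$
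For $p=-1/d$ the right side is the minimum. The case $p=0$ is the Prékopa–Leindler inequality. If $0<p<\infty$, the integrals are positive and equality holds, then $f_1(ax+b)=cf_0(x)$ a.e. for some $a,c>0$ and $b\in\mathbb R^d$ (Dubuc [Du]).

**Scaling.** Let $F>0$ be homogeneous of degree one on a class of sets closed under sums and dilations. If always $F((1-t)A+tB)\ge\min\{F(A),F(B)\}$, then $F(A+B)\ge F(A)+F(B)$. To see this, apply the hypothesis to $A/F(A)$ and $B/F(B)$ with $t=F(B)/(F(A)+F(B))$.

**Logarithmic Brunn–Minkowski inequality** ([OAI]; see also [LSX]). For origin-symmetric convex bodies in any dimension,
$$|K^{1-t}L^t|\ge|K|^{1-t}|L|^t.\tag{2.1}$$
This recent result is used only for Theorem B(2).

## 3. Sets with bounded fractional mean curvature

In this section we work in $\mathbb R^d$. Later $d$ will be $n$ or $n+1$. Write
$$k(z)=|z|^{-d-s},\quad I(A,B)=\int_A\int_Bk(x-y)\,dy\,dx,\quad P(E)=I(E,E^c),\quad J_a(E)=P(E)-a|E|.$$
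We use three standard facts (see [BLP, CRS]).

- $P(E\cup F)+P(E\cap F)\le P(E)+P(F)$.
- $P$ is lower semicontinuous in $L^1$, and subsets of a fixed ball with bounded $P$ are precompact in $L^1$.
- $P(E)\ge c|E|^{1-s/d}$ when $|E|<\infty$.

Put $k_\varepsilon(z)=(\varepsilon^2+|z|^2)^{-(d+s)/2}$ and $c_\varepsilon=\int k_\varepsilon$, so that $c_\varepsilon\to\infty$ as $\varepsilon\to0$. Then $H_E=\lim H_E^\varepsilon$, where
$$H_E^\varepsilon(x)=c_\varepsilon-2\int_Ek_\varepsilon(y-x)\,dy .$$

If a half-space $\Pi$ contains $E$ and $x\in\partial\Pi$, then $H^\varepsilon_E(x)=2\int_{\Pi\setminus E}k_\varepsilon(y-x)\,dy$. In particular, on the boundary of a ball $B$ of radius $r$, $H_B^\varepsilon$ increases to $c_*r^{-s}$, where $c_*<\infty$ because $s<1$. If $|E\cap B|=0$ and $x\in\partial B$, then
$$H_E^\varepsilon(x)=-H_B^\varepsilon(x)+2\int_{(E\cup B)^c}k_\varepsilon(y-x)\,dy.\tag{3.1}$$
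So $H_E(x)$ exists in $(-\infty,\infty]$ at such points.

**Definition.** A compact set $A$ of positive measure is an *$a$-subsolution* if $H_A(x)\le a$ whenever $x\in A\cap\partial B$ for some open ball $B$ disjoint from $A$.

Chambolle, Novaga and Ruffini [CNR] used the power concavity of the kernel to show that fractional mean curvature flow preserves convexity. The next lemma rests on the same property.

**Lemma 3.1.**

(a) If $A_i$ is an $a_i$-subsolution for $i=0,1$, then $(1-t)A_0+tA_1$ is a $((1-t)a_0+ta_1)$-subsolution.

(b) If $A$ is a nonconvex $a$-subsolution, then $\operatorname{conv}A$ is an $(a-\delta)$-subsolution for some $\delta>0$.

(c) If $A_0,A_1$ are convex $a$-subsolutions with $|A_0|\ne|A_1|$, then $\frac12(A_0+A_1)$ is an $(a-\delta)$-subsolution for some $\delta>0$.

*Proof.* Since $k_\varepsilon^{-1/(d+s)}$ is convex, BBL gives, for compact sets $A_0,A_1$ and any points $x_0,x_1$,
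$$c_\varepsilon-H^\varepsilon_{(1-t)A_0+tA_1}\big((1-t)x_0+tx_1\big)\ge M_{-1/s}\big(c_\varepsilon-H^\varepsilon_{A_0}(x_0),\ c_\varepsilon-H^\varepsilon_{A_1}(x_1)\big).\tag{3.2}$$

(a) Let $B$ be an exterior ball at $x=(1-t)x_0+tx_1$, with $x_i\in A_i$. Then $(B-tx_1)/(1-t)$ is an exterior ball for $A_0$ at $x_0$, and likewise for $A_1$. Hence $H_{A_i}(x_i)$ is finite and at most $a_i$. As $c_\varepsilon\to\infty$, the right side of (3.2) equals
$$c_\varepsilon-(1-t)H_{A_0}(x_0)-tH_{A_1}(x_1)+o(1).$$
This proves (a).

(b) Let $M=\operatorname{conv}A$ and $\delta=2|M\setminus A|(\operatorname{diam}M)^{-d-s}$. Since $A$ is closed and differs from the convex body $M$, we have $\delta>0$. Each $x\in\partial M$ is a convex combination of finitely many points $x_i\in A\cap\partial M$. At these points $H_M(x_i)\le H_A(x_i)-\delta\le a-\delta$. By (3.2) with $A_0=A_1=M$, the function $H^\varepsilon_M$ is quasiconvex. So $H_M(x)\le\max_iH_M(x_i)\le a-\delta$.

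(c) Let $x=\frac12(x_0+x_1)$ be a boundary point of $M=\frac12(A_0+A_1)$ with outer normal $\nu$. Then $\nu$ is an outer normal to $A_i$ at $x_i$. Let $\rho,\rho_0,\rho_1$ be the radial functions of $M-x$, $A_0-x_0$, $A_1-x_1$ on the hemisphere $\Sigma=\{\omega:\omega\cdot\nu<0\}$. Then
$$H_M(x)=\frac2s\int_\Sigma\rho^{-s},\qquad H_{A_i}(x_i)=\frac2s\int_\Sigma\rho_i^{-s},\qquad \rho\ge\frac{\rho_0+\rho_1}2 .$$
The function $r^{-s}$ is decreasing and uniformly convex on bounded intervals. Hence $H_M(x)\le a-c\|\rho_0-\rho_1\|_{L^2(\Sigma)}^2$. Moreover $|A_i|=\frac1d\int_\Sigma\rho_i^d$ gives $\big||A_0|-|A_1|\big|\le C\|\rho_0-\rho_1\|_{L^2(\Sigma)}$. Neither constant depends on $x$. ∎

Write $\operatorname{spt}E$ for the support of the measure $\mathbf 1_E\,dx$. The following Euler–Lagrange inequality goes back to [CRS]. We include the short calibration proof of Cabré [Ca].

**Lemma 3.2.** Let $P(E)<\infty$ and $a\in\mathbb R$. Let $B$ be an open ball with $|E\cap B|=0$, and let $x\in\partial B\cap\operatorname{spt}E$. Suppose that $P(E)-P(E\setminus Z)\le a|Z|$ for all $Z\subset E$ lying in some neighbourhood of $x$. Then $H_E(x)\le a$.

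*Proof.* Shrink $B$ so that $\overline B\cap\operatorname{spt}E=\{x\}$, and choose the origin so that $B=B_r$. The sets $Z=E\cap B_{r+\delta}$ have positive measure and, up to null sets, shrink to $x$ as $\delta\to0$. We have
$$P(E)-P(E\setminus Z)=I(Z,E^c)-I(Z,E\setminus Z).$$
The two terms are finite, being at most $P(E)$ and $P(B_{r+\delta})$.

If $k$ is replaced by $k_\varepsilon$, the right side equals $\int_ZH^\varepsilon_{E\setminus B_{|y|}}(y)\,dy$, because the interactions of $Z$ with itself cancel by antisymmetry. By (3.1) and monotone convergence,
$$a|Z|\ge\int_Z\Phi(y)\,dy,\qquad \Phi(y)=-c_*|y|^{-s}+2\int_{(E\cup B_{|y|})^c}k(y'-y)\,dy'.$$
By Fatou's lemma $\Phi$ is lower semicontinuous, and $\Phi(x)=H_E(x)$. Divide by $|Z|$ and let $\delta\to0$. ∎

Call a bounded set $E$ of positive measure *inward $a$-minimizing* if $J_a(E)\le J_a(F)$ for all $F\subset E$.

**Lemma 3.3.** An inward $a$-minimizing set $E$ agrees with $\operatorname{spt}E$ up to a null set. If we identify the two, then $E$ is an $a$-subsolution and $J_a(E+B_\rho)\le J_a(E)$ for every $\rho>0$.

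*Proof.* We first prove the density estimate of [CRS]. Let $x\in\operatorname{spt}E$, $Z=E\cap B_r(x)$ and $V(r)=|Z|>0$. Comparison with $E\setminus Z$ gives $P(Z)\le aV(r)+2I(Z,B_r(x)^c)$. For small $r$, the isoperimetric inequality then yields
$$V(r)^{1-s/d}\le C\int_0^r(r-\tau)^{-s}\,dV(\tau).$$
Put $W(r)=\int_0^rV^{1-s/d}$. Integration gives $W\le Cr^{1-s}V$, and therefore $(W^{s/d})'\ge c\,r^{-(1-s)(1-s/d)}$. Thus $W\ge cr^{d+1-s}$ and $V\ge cr^d$. Lebesgue's density theorem gives $|\operatorname{spt}E\setminus E|=0$. By Lemma 3.2, $E$ is an $a$-subsolution.

For any bounded $F$ with $P(F)<\infty$ and any $z$, submodularity gives
$$J_a(F\cup(E+z))\le J_a(F)+J_a(E+z)-J_a(F\cap(E+z))\le J_a(F).$$
Let $z_0=0,z_1,\dots$ be dense in $B_\rho$, and put $U=\bigcup_j(E+z_j)$. By induction and lower semicontinuity, $J_a(U)\le J_a(E)$.

Finally let $N=(E+B_\rho)\setminus U$. The continuous function $z\mapsto|N\cap(E+z)|$ vanishes on $B_\rho$. Its integral over $B_\rho$ is $\int_N|E\cap B_\rho(y)|\,dy$, and this integrand is positive. So $|N|=0$. ∎

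From now on, inward minimizing sets are identified with their supports. The next lemma converts curvature bounds into energy bounds without any regularity theory.

**Lemma 3.4 (sliding).** Let $(A_t)_{0\le t\le1}$ be a Hausdorff-continuous family of $a$-subsolutions. Let $O\subset D$ be bounded open sets with $P(O)<\infty$, $A_0\subset O$, and $A_t\subset D$ for all $t$. For each $b>a$ there is a set $G\subset D$ which contains $\bigcup_tA_t$ up to a null set and satisfies $J_b(G)\le J_b(O)$.

*Proof.* Let $G$ minimize $J_b$ among the sets with $O\subset G\subset D$, and put $S=\operatorname{spt}(G^c)$. The function $g(t)=\operatorname{dist}(A_t,S)$ is continuous and $g(0)>0$. Fix $r>0$ smaller than both $g(0)$ and $\operatorname{dist}(\bigcup_tA_t,D^c)$. It suffices to show that $g$ never equals $r$.

Suppose that $g(t)=r=|x-y|$ with $x\in A_t$ and $y\in S$. Then $y\in D$.

The ball $B_r(y)$ misses $A_t$, so $H_{A_t}(x)\le a$.

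The ball $B_r(x)$ misses $S$. For $Z\subset G^c$ near $y$, minimality gives $P(G^c)-P(G^c\setminus Z)\le-b|Z|$. Lemma 3.2 applied to $G^c$ yields $H_G(y)=-H_{G^c}(y)\ge b$.

For $0<\theta<1$ the set $A_t+\theta(y-x)$ misses $S$, so it lies in $G$ up to a null set. By continuity of translations in $L^1$, the same holds for $\theta=1$. Hence $H^\varepsilon_G(y)\le H^\varepsilon_{A_t}(x)$ for every $\varepsilon$. This gives $b\le a$, a contradiction. ∎

**Corollary 3.5.** Let $(A_t)_{0\le t\le1}$ be an increasing Hausdorff-continuous family of $a$-subsolutions, and suppose that $A_0$ is inward $a'$-minimizing for some $a'$. Then $J_a(A_1)\le J_a(A_0)$.

*Proof.* Apply Lemma 3.4 with $O=A_0+B_\rho$, $D=A_1+B_\rho$ and $b=a+\rho$. By Lemma 3.3, $P(O)\le P(A_0)+a'|O\setminus A_0|$. As $\rho\to0$, we have $O\to A_0$ and $G\to A_1$ in $L^1$. Conclude by lower semicontinuity. ∎

## 4. Proof of Theorem A

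### Part 1

The argument is suggested by Giusti's theorem [Gi], which relates the classical Cheeger constant to graphs of constant mean curvature. Hats denote functionals in $\mathbb R^{n+1}$.

Let $\gamma=\int_{\mathbb R}(1+\tau^2)^{-(n+1+s)/2}d\tau$, so that $\int_{\mathbb R}\hat k(z,\tau)\,d\tau=\gamma|z|^{-n-s}$. Splitting the complement of $E\times[0,R]$ into $E^c\times\mathbb R$ and $E\times[0,R]^c$ gives
$$\hat P(E\times[0,R])\le\gamma RP_s(E)+C|E|R^{1-s}.\tag{4.1}$$

In the other direction, let $G\subset\Omega'\times\mathbb R$ be bounded, with $\Omega'\Subset\Omega$. Let $G_x$ be its vertical sections and $\ell(x)=|G_x|$. Since $|G_x\,\triangle\,(G_y+\tau)|\ge|\ell(x)-\ell(y)|$ for every $\tau$,
$$\hat P(G)\ge\frac\gamma2\iint\frac{|\ell(x)-\ell(y)|}{|x-y|^{n+s}}\,dx\,dy=\gamma\int_0^\infty P_s(\{\ell>r\})\,dr\ge\gamma\,h_s(\Omega)\,|G|.\tag{4.2}$$

Let $\Omega=(1-t)\Omega_0+t\Omega_1$ and $b>a>\max_ih_s(\Omega_i)$. Choose $E_i\Subset\Omega_i$ with $P_s(E_i)<a|E_i|$. By (4.1), $\hat J_{\gamma a}(E_i\times[0,R])<0$ for large $R$. A minimizer $C_i$ of $\hat J_{\gamma a}$ among the subsets of $E_i\times[0,R]$ therefore has positive measure and is inward $\gamma a$-minimizing.

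By Lemmas 3.3 and 3.1(a), $C=(1-t)C_0+tC_1$ is a $\gamma a$-subsolution. It lies in $\Omega'\times\mathbb R$ for some open $\Omega'\Subset\Omega$. Fix a finite union of open balls $O$ with $C\subset O\subset\Omega'\times\mathbb R$.

Apply Lemma 3.4 to the translates $C+\tau e_{n+1}$, $0\le\tau\le T$, with $D$ a sufficiently long piece of $\Omega'\times\mathbb R$. We obtain a set $G_T$ containing all these translates, so $|G_T|\to\infty$ as $T\to\infty$. By (4.2),
$$\gamma\,(h_s(\Omega)-b)\,|G_T|\le\hat J_{\gamma b}(G_T)\le\hat J_{\gamma b}(O).$$
The right side does not depend on $T$, so $h_s(\Omega)\le b$. Thus $h_s(\Omega)\le\max_ih_s(\Omega_i)$. Since $h_s$ is homogeneous of degree $-s$, scaling proves part 1.

### Part 2

Fix $a\ge h_s(K)$. By a *minimizer* we mean a set of positive measure that minimizes $J_a$ among the subsets of $K$. For $a=h_s(K)$ these are the Cheeger sets. Minimizers exist by compactness and the isoperimetric inequality, and they are inward $a$-minimizing.

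*Claim. Let $E$ be a minimizer, and let $M$ be a convex $(a-\delta)$-subsolution with $\delta>0$ and $E\subset M\subset K$. Then $E=M$.*

Put $A_t=(1-t)E+tM$. This family is increasing, because $E\subset M$ and $M$ is convex. By Lemma 3.1(a), $A_t$ is an $(a-t\delta)$-subsolution.

Fix $0<\tau<1$. Corollary 3.5 on $[0,\tau]$ gives $J_a(A_\tau)\le J_a(E)$, so $A_\tau$ is a minimizer. Being a compact union of convex bodies, it equals its support. Corollary 3.5 on $[\tau,1]$, with the parameter $a-\tau\delta$, now gives
$$J_a(M)+\tau\delta\,|M\setminus A_\tau|\le J_a(A_\tau)\le J_a(M).$$
Hence $A_\tau=M$. Letting $\tau\to0$ proves the claim.

If a minimizer $E$ were not convex, Lemma 3.1(b) and the claim would give $E=\operatorname{conv}E$, a contradiction. So all minimizers are convex.

Let $E,E'$ be two minimizers. By submodularity $F=E\cup E'$ is also a minimizer, and hence is convex. If $|F|>|E|$, then Lemma 3.1(c) and the claim give $E=\frac12(E+F)$, which is impossible. So $E=F$, and likewise $E'=F$. Thus there is a unique minimizer $E_a$, and it is convex.

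The inequality $P_s(E_a)\le a|E_a|$ bounds $P_s(E_a)$ from above and $|E_a|$ from below, locally uniformly in $a$. Compactness and uniqueness show that $a\mapsto|E_a|$ is continuous on $[h_s(K),\infty)$. Comparison with $K$ gives $a|K\setminus E_a|\le P_s(K)$. So each $V\in[|C_K|,|K|)$ equals $|E_a|$ for some $a$. The subsets of $K$ of volume $V$ with least perimeter are then exactly the minimizers of $J_a$. The case $V=|K|$ is trivial.

### Part 3

Put $a=P_s(K)/|K|\ge h_s(K)$. If $C_K=K$, then $H_K\le a$ by Lemma 3.3.

Conversely, suppose that $H_K\le a$ on $\partial K$. Then $(1-t)C_K+tK$ is an increasing family of $a$-subsolutions. Corollary 3.5 gives
$$0=J_a(K)\le J_a(C_K)=(h_s(K)-a)\,|C_K|.$$
So $a=h_s(K)$, and $K$ is its own Cheeger set. ∎

## 5. Proof of Theorem B

From now on $k_\varepsilon(z)=(\varepsilon^2+|z|^2)^{-(n+\alpha)/2}$ and $c_\varepsilon=\int k_\varepsilon=c\,\varepsilon^{-\alpha}$. Let $\Lambda_\varepsilon(K)$ be the norm of the operator $u\mapsto\mathbf 1_K(k_\varepsilon*u)$ on $L^2(K)$. This operator is compact and self-adjoint with positive kernel, so $\Lambda_\varepsilon(K)$ is an eigenvalue with a nonnegative eigenfunction. By the spectral theorem,
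$$\Lambda_\varepsilon(K)=\lim_{N\to\infty,\ N\text{ even}}Z_N(K)^{1/N},\qquad Z_N(K)=\int_{K^{N+1}}\prod_{j=1}^Nk_\varepsilon(x_j-x_{j-1})\,dx .\tag{5.1}$$

**Lemma 5.1.** $c_\varepsilon-\Lambda_\varepsilon(K)\to\lambda_2(K)$ as $\varepsilon\to0$, and $\lambda_2(K)$ has a nonnegative minimizer.

*Proof.* Define $\mathcal E_\varepsilon$ like $\mathcal E$, but with the kernel $k_\varepsilon$. Then $c_\varepsilon-\Lambda_\varepsilon(K)$ is the minimum of $\mathcal E_\varepsilon$ on the unit sphere of $L^2(K)$. It is at most $\lambda_2(K)$ and is attained by some $u_\varepsilon\ge0$.

The Fourier symbol of $\mathcal E_\varepsilon$ is $\int(1-\cos\xi\cdot z)k_\varepsilon(z)\,dz$. It increases as $\varepsilon$ decreases, and it tends to $c_\varepsilon$ as $|\xi|\to\infty$. So for each $\delta>0$ there is $R$ such that
$$\int_{|\xi|>R}|\hat u_\varepsilon|^2\le2\lambda_2(K)/c_\delta\qquad\text{for all }\varepsilon\le\delta .$$
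The supports are bounded, so $u_\varepsilon$ converges in $L^2$ and a.e. along a sequence $\varepsilon\to0$. By Fatou's lemma, the limit $u$ satisfies $\mathcal E(u)\le\lim(c_\varepsilon-\Lambda_\varepsilon(K))$. ∎

By (5.1) and Lemma 5.1, for any convex bodies $K,L,M$,
$$Z_N(M)\ge\min\{Z_N(K),Z_N(L)\}\ \text{ for all }N,\varepsilon\quad\Longrightarrow\quad\lambda_2(M)\le\max\{\lambda_2(K),\lambda_2(L)\}.\tag{5.2}$$

### Part 1

Translate so that the fixed point is the origin. The isometry group $\Gamma$ of $K+L$ is then a closed subgroup of $O(n)$ with no nonzero fixed vector.

Following the use of Gaussian mixtures in [ENT], write
$$k_\varepsilon(z)=\int_{\mathbb R}e^{-e^{2\sigma}|z|^2/2}\,\pi(\sigma)\,d\sigma,\qquad \pi(\sigma)=c\exp\big((n+\alpha)\sigma-\tfrac12\varepsilon^2e^{2\sigma}\big).$$
The weight $\pi$ is log-concave, and
$$Z_N(K)=\int_{\mathbb R^N}G(K,\sigma)\prod_j\pi(\sigma_j)\,d\sigma,\qquad G(K,\sigma)=\int_{K^{N+1}}e^{-\frac12\sum_je^{2\sigma_j}|x_j-x_{j-1}|^2}dx.\tag{5.3}$$

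**Lemma 5.2.** If $K,L$ are $\Gamma$-invariant and $K_t=(1-t)K+tL$, then $G(K_t,\sigma)$ is log-concave jointly in $(t,\sigma)\in[0,1]\times\mathbb R^N$.

*Proof.* We use the $L^2$ method of Cordero-Erausquin, Fradelizi and Maurey [CFM]; compare also [CE]. Take the coordinates $z_0=x_0$ and $z_j=x_j-x_{j-1}$, on which $\Gamma$ acts diagonally. The set $\mathcal C=\{(t,z):0\le t\le1,\ x\in K_t^{N+1}\}$ is compact, convex and $\Gamma$-invariant.

Let $V$ be $\delta^{-1}\operatorname{dist}(\cdot,\mathcal C)^2$, radially mollified at scale $\delta$. It is smooth, convex and $\Gamma$-invariant, with bounded Hessian. As $\delta\to0$, $e^{-V-\delta|z_0|^2/2}$ tends to $\mathbf 1_{\mathcal C}$ pointwise, with an integrable majorant. So we may replace $\mathbf 1_{\mathcal C}$ by this function.

Restrict $(t,\sigma)$ to a line with parameter $\tau$, and rescale each $z_j$. It then suffices to show that $\psi''(0)\ge0$, where
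$$\psi(\tau)=-\log\int e^{-\Phi(\tau,z)}dz,\qquad \Phi(\tau,z)=V(\tau,z)+\tfrac12|e^{\tau A}z|^2 .$$
Here $V$ is jointly convex and $\Gamma$-invariant, and $A$ acts on each $z_j$ as a scalar.

Let $\mathbb E$ be the expectation for the probability density proportional to $e^{-\Phi(0,\cdot)}$. Put $\mathsf L=\Delta-\nabla\Phi\cdot\nabla$ and $f=\Phi_\tau-\mathbb E\Phi_\tau$. Then $\psi''(0)=\mathbb E\Phi_{\tau\tau}-\mathbb Ef^2$. For $u\in C_c^\infty$, integration by parts gives
$$\mathbb E[f\,\mathsf Lu]=-\mathbb E[\nabla f\cdot\nabla u],\qquad \mathbb E(\mathsf Lu)^2=\mathbb E\big[\|D^2u\|_{HS}^2+D_z^2\Phi(\nabla u,\nabla u)\big].$$
With $\zeta=(1,\nabla u)$, it follows that
$$\psi''(0)=\mathbb E\big[\|D^2u\|_{HS}^2+D^2_{(\tau,z)}\Phi(\zeta,\zeta)\big]-\mathbb E(f-\mathsf Lu)^2 .$$
Since $V$ is convex,
$$D^2_{(\tau,z)}\Phi(\zeta,\zeta)\ge2|Az|^2+4Az\cdot\nabla u+|\nabla u|^2\ge-|\nabla u|^2 .$$

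If $u$ is $\Gamma$-invariant, then $\mathbb E\nabla u$ is fixed by $\Gamma$ and so vanishes. Since $D_z^2\Phi\ge\mathrm{Id}$, the Poincaré inequality of [BL], applied to each partial derivative of $u$, gives $\mathbb E|\nabla u|^2\le\mathbb E\|D^2u\|_{HS}^2$. Hence $\psi''(0)\ge-\mathbb E(f-\mathsf Lu)^2$.

The functions $\mathsf Lu$ with $u\in C_c^\infty$ are dense among the mean-zero functions of $L^2$ [CFM]. Since $f$ is invariant, averaging over $\Gamma$ lets us approximate $f$ using invariant $u$. Thus $\psi''(0)\ge0$. ∎

For invariant $K,L$, Lemma 5.2, (5.3) and the Prékopa–Leindler inequality show that $Z_N(K_t)$ is log-concave in $t$. By (5.2) and scaling, part 1 holds for invariant bodies.

In general, let $K^\Gamma$ be the body with support function $\int_\Gamma h_{gK}\,dg$. For fixed $\sigma$, the function $G(\cdot,\sigma)$ is continuous and $O(n)$-invariant. By Prékopa–Leindler it is log-concave under Minkowski combinations. Since $K^\Gamma$ is a limit of convex combinations of the bodies $gK$, we get $G(K^\Gamma,\sigma)\ge G(K,\sigma)$.

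Hence $\lambda_2(K^\Gamma)\le\lambda_2(K)$, and likewise for $L$. Since $K^\Gamma+L^\Gamma=(K+L)^\Gamma=K+L$, part 1 follows from the invariant case.

### Part 2

We transfer (2.1) to path space, in the spirit of [Sa, LLS2]. Write
$$k_\varepsilon(z)=\int_{\mathbb R}\mathbf 1_{\{|z|\le e^\rho\}}\,\omega(\rho)\,d\rho,\qquad \omega(\rho)=(n+\alpha)e^{2\rho}(\varepsilon^2+e^{2\rho})^{-1-(n+\alpha)/2}.$$
The weight $\omega$ is log-concave, and $Z_N(K)=\int|C(K,\rho)|\prod_j\omega(\rho_j)\,d\rho$, where
$$C(K,\rho)=\{x\in K^{N+1}:\ |x_j-x_{j-1}|\le e^{\rho_j}\text{ for }1\le j\le N\}$$
is an origin-symmetric convex body. Testing against the linear functionals $\xi\cdot x_j$ and $\xi\cdot(x_j-x_{j-1})$ shows that
$$C(K,\rho)^{1-t}C(L,\rho')^t\subset C\big(K^{1-t}L^t,\ (1-t)\rho+t\rho'\big).$$
By (2.1) and Prékopa–Leindler in the variable $\rho$,
$$Z_N(K^{1-t}L^t)\ge Z_N(K)^{1-t}Z_N(L)^t .$$
By (5.2), this proves the logarithmic inequality when $\lambda_2(K)=\lambda_2(L)$. The general case follows from homogeneity and $(aK)^{1-t}(bL)^t=a^{1-t}b^tK^{1-t}L^t$.

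Suppose that equality holds in part 1. After dilating $K$ and $L$, we have $\lambda_2(K)=\lambda_2(L)=\lambda_2(K_t)$ for some $0<t<1$. Since $M=K^{1-t}L^t\subset K_t$, it follows that $\lambda_2(M)=\lambda_2(K_t)$. So a nonnegative minimizer $u$ for $M$ is also a minimizer for $K_t$.

If $M\ne K_t$, test its Euler–Lagrange equation with a nonzero $\varphi\ge0$ in $C_c^\infty(\operatorname{int}K_t\setminus M)$. This gives
$$\iint u(x)\varphi(y)|x-y|^{-n-\alpha}\,dx\,dy=0,$$
which is false. Therefore $M=K_t$, so $(1-t)h_K+th_L\le h_K^{1-t}h_L^t$ and $K=L$. Conversely, dilates give equality by homogeneity. ∎

## 6. Proof of Theorem C

Let $\mathcal Lu(x)=\mathrm{p.v.}\int(u(x)-u(y))|x-y|^{-n-\alpha}dy$. The next lemma replaces the Hessian inequality in the classical concavity maximum principle. Its proof uses the refinement of BBL for functions with equal maximal sections, which goes back to Bonnesen and to Dancs and Uhrin [DU]. The endpoint $m=1+\alpha$ also occurs in the results of [LSZ].

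**Lemma 6.1.** Let $0<m\le1+\alpha$ and $0<\theta<1$. Let $w_0,w_1,w\ge0$ be bounded and continuous on $\mathbb R^n$, of class $C^2$ near $0$, and equal to $1$ at $0$. Suppose that
$$w((1-\theta)y+\theta z)\ge(1-\theta)w_0(y)+\theta w_1(z)\qquad\text{whenever }w_0(y)w_1(z)>0.$$
Then
$$\mathcal L(w^m)(0)\le(1-\theta)\,\mathcal L(w_0^m)(0)+\theta\,\mathcal L(w_1^m)(0).$$

*Proof.* The hypothesis is an equality at $y=z=0$, so the three gradients at $0$ coincide. Choose orthogonal coordinates $z=(z',\tau)\in\mathbb R^{n-1}\times\mathbb R$ in which the last component of this gradient vanishes. Put
$$F(\tau)=\int_{\mathbb R^{n-1}}(w^mk_\varepsilon)(z',\tau)\,dz',$$
and define $F_0,F_1$ in the same way. By dominated convergence applied to second differences,
$$\int F=c_\varepsilon-\mathcal L(w^m)(0)+o(1)\qquad(\varepsilon\to0),\tag{6.1}$$
and likewise for $F_0,F_1$.

With $\phi=(\varepsilon^2+|z|^2)^{1/2}$ we have $(w^mk_\varepsilon)^{-1/(n-1)}=\phi^aw^{-b}$, where $a=\frac{n+\alpha}{n-1}$ and $b=\frac m{n-1}$. Since $a\ge b+1$, the function $(\phi,w)\mapsto\phi^aw^{-b}$ is convex. It increases in $\phi$ and decreases in $w$, and $\phi$ is convex in $z$. So BBL applies in $\mathbb R^{n-1}$ with $p=-1/(n-1)$, and gives
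$$F((1-\theta)\tau_0+\theta\tau_1)\ge\min\{F_0(\tau_0),F_1(\tau_1)\}.$$

Let $S_i=\sup F_i$ and $S=\min\{S_0,S_1\}$. Apply the one-dimensional Brunn–Minkowski inequality to the superlevel sets at heights below $S$, and use $\min\{F_i,S\}\ge(S/S_i)F_i$. This yields
$$\int F\ge(1-\theta)\frac S{S_0}\int F_0+\theta\frac S{S_1}\int F_1.\tag{6.2}$$

Choose $\eta$ with $\max\{1,\alpha\}<\eta<\min\{2,1+\alpha\}$. There is $g\in\mathbb R^{n-1}$ such that $|w_i^m(z)-1-g\cdot z'|\le C|z|^\eta$ on $\mathbb R^n$. The linear term integrates to zero on each section. With $r=(\varepsilon^2+\tau^2)^{1/2}$ we get
$$|F_i(\tau)-c'r^{-1-\alpha}|\le Cr^{\eta-1-\alpha}\le C\varepsilon^{\eta-1-\alpha},$$
where $c'>0$ depends only on $n$ and $\alpha$. Hence $S/S_i=1+O(\varepsilon^\eta)$. Since $c_\varepsilon\varepsilon^\eta\to0$, inserting (6.1) into (6.2) proves the lemma. ∎

We use the following standard facts for $1\le q<2$ (see [FL], and [RS] for regularity). On a bounded open set $\Omega$, $\lambda_q(\Omega)$ has an extremal in the energy completion of $C_c^\infty(\Omega)$, unique up to a factor. A suitable multiple $u_\Omega$ is bounded, is positive and smooth in $\Omega$, vanishes outside $\Omega$, and solves $\mathcal Lu_\Omega=u_\Omega^{q-1}$ in $\Omega$. If $\Omega$ is smooth, $u_\Omega$ is continuous on $\mathbb R^n$. Testing the equation with $u_\Omega$ gives
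$$\int u_\Omega^q=\lambda_q(\Omega)^{-q/(2-q)}.\tag{6.3}$$

Put $m=\alpha/(2-q)$ and $v_\Omega=u_\Omega^{1/m}$. The assumption on $q$ gives $m\le1+\alpha$. We claim that, for $\Omega=(1-t)\Omega_0+t\Omega_1$,
$$v_\Omega((1-t)x_0+tx_1)\ge(1-t)v_{\Omega_0}(x_0)+tv_{\Omega_1}(x_1)\qquad(x_i\in\Omega_i).\tag{6.4}$$

**Smooth sets.** We first prove (6.4) for three smooth bounded open sets with $(1-t)\overline{\Omega_0}+t\overline{\Omega_1}\subset\Omega$. Write $v=v_\Omega$ and $v_i=v_{\Omega_i}$. The maximum
$$M=\max_{\overline{\Omega_0}\times\overline{\Omega_1}}\frac{(1-t)v_0(x_0)+tv_1(x_1)}{v((1-t)x_0+tx_1)}>0$$
is attained at some pair $(x_0,x_1)$. Put $x=(1-t)x_0+tx_1$, $\beta_i=v_i(x_i)$ and $\beta=(1-t)\beta_0+t\beta_1=Mv(x)$. Define
$$w(z)=\frac{Mv(x+\beta z)}\beta,\qquad w_i(z)=\frac{v_i(x_i+\beta_iz)}{\beta_i}\quad\text{if }\beta_i>0.$$
Since $m(2-q)=\alpha$, the equations give $\mathcal L(w_i^m)(0)=1$ and $\mathcal L(w^m)(0)=M^\alpha$.

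If both $\beta_i$ are positive, the definition of $M$ gives the hypothesis of Lemma 6.1 with $\theta=t\beta_1/\beta$. Hence $M^\alpha\le1$.

If $\beta_0=0$, keeping $x_0$ fixed gives $w\ge w_1$ on $\mathbb R^n$, with equality at $0$. So again $M^\alpha\le1$. The case $\beta_1=0$ is symmetric. Thus $M\le1$, which is (6.4).

**General sets.** Exhaust $\Omega_0$, $\Omega_1$ and $\Omega$ by smooth open sets satisfying the inclusion above. Their normalized extremals form minimizing sequences. By the compact embedding into $L^q$, uniqueness and (6.3), the corresponding solutions converge to $u_{\Omega_0}$, $u_{\Omega_1}$ and $u_\Omega$ in $L^q$, and a.e. along a subsequence. So (6.4) holds for almost every pair, and for every pair by interior continuity.

**Conclusion.** Taking $\Omega_0=\Omega_1$ convex in (6.4) shows that $u_\Omega^{(2-q)/\alpha}$ is concave.

Next apply BBL with $p=1/(mq)$ to the functions $u^q=v^{mq}$. By (6.3),
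$$\Big(\int u_\Omega^q\Big)^{1/(n+mq)}=\lambda_q(\Omega)^{-1/\kappa}.$$
So $\lambda_q^{-1/\kappa}$ is concave under Minkowski combinations. It is homogeneous of degree one, and the inequality of Theorem C follows.

If equality holds, Dubuc's theorem shows that $\Omega_0$ and $\Omega_1$ are homothetic up to null sets. If they are convex, they are therefore homothetic. The converse follows from homogeneity and translation invariance. ∎
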